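\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cat}{{\rm CAT}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\ddb}{i\partial\overline{\partial}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\md}{md}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{cor}[main]{Corollary}

\title{K\"ahler groups and pluriharmonic maps\\ to singular spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the Siu--Sampson theorem to two classes of singular targets: all $\cat(0)$ polyhedral complexes with finitely many shapes, of any dimension and not necessarily locally finite, and all complete $\cat(0)$ spaces of dimension at most $3$. If a K\"ahler group acts on such a space without a fixed point at infinity, its equivariant harmonic maps are pluriharmonic. We deduce that a non-elementary action of a K\"ahler group on a piecewise hyperbolic $\cat(-1)$ complex factors, on an invariant convex subset, through a fibration over a Riemann surface. The same holds for actions with discrete orbits on $\cat(-1)$ spaces of dimension at most $3$, and this bound is sharp. We also show that a closed K\"ahler manifold with the homotopy type of a compact nonpositively curved polyhedron has a Stein universal cover.
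\end{abstract}

\tableofcontents

\section{Introduction}

This article is about the actions of {\it K\"ahler groups}, that is, of fundamental groups of closed K\"ahler manifolds, on singular spaces of nonpositive curvature. General references are~\cite{abckt,py} for K\"ahler groups and~\cite{bh} for $\cat(\kappa)$ spaces.

For actions on symmetric spaces, the basic tool is the theorem of Siu~\cite{siu} and Sampson~\cite{sampson}: an equivariant harmonic map is {\it pluriharmonic}, which means that its restriction to every holomorphic disc is harmonic. Carlson and Toledo~\cite{ct} used it to show that maps to closed real hyperbolic manifolds factor, up to homotopy, through circles or Riemann surfaces. Gromov and Schoen~\cite{gs} extended the theorem to a class of complexes containing the locally finite trees and Euclidean buildings. Their regularity theory was later carried over to $\R$-trees~\cite{sun}, to hyperbolic buildings and other complexes in which any two adjacent cells lie in a common smooth totally geodesic piece~\cite{dm,dmv}, and to arbitrary Euclidean buildings~\cite{bdm}. In these works one shows that, away from a set of codimension $2$, a harmonic map locally takes its values in a smooth piece of the target. A general polyhedron has no such pieces. For arbitrary $\cat(0)$ targets there are Bochner inequalities for the energy density~\cite{freidin,zzz}, but they involve the Ricci curvature of the source and do not give pluriharmonicity.

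Delzant and Py~\cite{dp} pointed out that the Siu--Sampson theorem was missing even for cubical complexes. They classified cubulable K\"ahler groups without it, using hyperplanes and the {\it cuts} of Delzant and Gromov~\cite{dg}. Such methods need codimension one subgroups. They say nothing about groups with property (T), many of which act on negatively curved polyhedra~\cite{cckw}.

We prove the missing theorem for all polyhedra, and also for spaces with no cell structure, provided that their dimension is at most $3$. Throughout, $\kappa\in\{0,-1\}$. We call a complete $\cat(\kappa)$ space $X$ {\it $\kappa$-admissible} if it satisfies one of the following conditions.
\begin{itemize}
\item[(P)] $X$ is a polyhedral complex whose cells have constant curvature $\kappa$ and fall into finitely many isometry classes~\cite[I.7]{bh}.
\item[(D)] $X$ has dimension at most $3$ in the sense of Kleiner~\cite{kleiner}: its compact subsets have topological dimension at most $3$.
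\end{itemize}
Local compactness is not assumed in either case. Groups act by isometries, which in case (P) are required to preserve the cell structure.

\begin{main}\label{A}
Let $M$ be a closed K\"ahler manifold whose fundamental group acts on a $\kappa$-admissible space $X$. Assume that the action has no fixed point in the visual boundary $\partial_\infty X$, or that it is free, properly discontinuous and cocompact. Then equivariant harmonic maps $\tM\to X$ exist, and all of them are pluriharmonic.
\end{main}

The existence statement is known; the new assertion is pluriharmonicity. In negative curvature we obtain a factorization theorem. An action is {\it non-elementary} if it fixes no point of $X\cup\partial_\infty X$ and preserves no geodesic line.

\begin{main}\label{B}
Let $M$ be a closed K\"ahler manifold. Consider a non-elementary action of $\pi_1(M)$ on a complete $\cat(-1)$ space $X$, and assume that one of the following holds:
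\begin{itemize}
\item $X$ is a piecewise hyperbolic complex with finitely many shapes;
\item $X$ has dimension at most $3$ and the orbits are discrete.
\end{itemize}
Then there is a holomorphic map with connected fibers $F:M\to\Sigma$ onto a closed hyperbolic $2$-orbifold such that the kernel of $F_*:\pi_1(M)\to\pi_1^{orb}(\Sigma)$ fixes a point of $X$.
\end{main}

The fixed point set of this kernel is an invariant convex set, on which the action factors through $\pi_1^{orb}(\Sigma)$. The case of trees is the factorization theorem of Gromov and Schoen.

\begin{cor}\label{C}
An infinite K\"ahler group which acts properly discontinuously and cocompactly on a piecewise hyperbolic $\cat(-1)$ complex, or on a complete $\cat(-1)$ space of dimension at most $3$, is virtually a surface group.
\end{cor}

In particular, a cocompact lattice in ${\rm PU}(n,1)$, $n\ge2$, has no such action on a piecewise hyperbolic complex of any dimension, although it is a $\cat(-1)$ group. By contrast, in connection with questions of Gromov and of Davis and Moussong, Panov~\cite{panov} constructed a piecewise {\it Euclidean} locally $\cat(0)$ metric on a compact quotient of the complex $2$-ball. So the classification of~\cite{dp} does not extend from cubes to general Euclidean cells. We nevertheless get the following restriction.

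\begin{main}\label{D}
If a closed K\"ahler manifold is homotopy equivalent to a finite piecewise Euclidean locally $\cat(0)$ complex, its universal cover is a Stein manifold.
\end{main}

Pluriharmonic maps to buildings play a similar role in Eyssidieux's work~\cite{eys} on the Shafarevich conjecture. Theorem~\ref{D} involves no linear representation.

We do not try to prove that a harmonic map $f$ is smooth away from a small set. We work instead with its pull-back tensor $\pi$, a degenerate metric on $M$. For any $\cat(0)$ target, we show that $\pi$ is of class $W^{1,2}$ and has a curvature tensor whose Ricci contraction is a nonpositive measure. The key observation is that this curvature tensor vanishes in the directions of $\ker\pi$, even where the rank of $\pi$ jumps. If the rank is at most $3$, the Ricci contraction therefore determines the curvature, and the term which occurs in Siu's formula has the right sign. If $X$ is a polyhedron, the component of $f$ normal to a cell has rank at most $1$ on the preimage of that cell, outside a set of capacity zero. The same observation then shows that no curvature concentrates there.

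Section~\ref{s2} contains the results which hold for all $\cat(0)$ targets. In section~\ref{s3} we prove a Gauss equation for polyhedral targets. Theorem~\ref{A} is proved in section~\ref{s4}, and the other three statements in section~\ref{s5}. Section~\ref{s6} discusses the hypotheses.

\section{The curvature of a harmonic map}\label{s2}

In this section and the next, $(M,g)$ is a closed connected Riemannian manifold of dimension $m\ge2$, and $\Gamma=\pi_1(M)$ acts on a complete $\cat(\kappa)$ space $X$. Indices refer to a local orthonormal frame $(E_i)$, and repeated indices are summed. We identify $TM$ with $T^*M$ and write $\Delta={\rm div}\,\nabla$.

\subsection{Preliminaries}

Let $f:\tM\to X$ be Lipschitz and equivariant. For almost every $x$ there is a nonnegative quadratic form $\pi_x$ such that, in a chart,
$$d(f(x+v),f(x+w))=\pi_x(v-w,v-w)^{1/2}+o(|v|+|w|);$$
see~\cite{kirchheim} and~\cite[\S2.3]{ks1}. The bounded tensor $\pi$ descends to $M$ and is called the {\it pull-back tensor} of $f$. Its rank is at most $\dim X$. Indeed, if $\pi_x$ has rank $k$, there is a small $k$-cube whose opposite faces have disjoint images, and the image of this cube has dimension at least $k$ by Lebesgue's covering theorem. We put
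$$e=\tr\pi,\qquad e'=e-(\text{largest eigenvalue of }\pi),\qquad \mathcal E(f)=\int_M e.$$

The map $f$ is {\it harmonic} if it minimizes $\mathcal E$ among equivariant maps. Minimizers in the Sobolev class are Lipschitz, and they exist for free, properly discontinuous, cocompact actions~\cite{ks1}. They also exist if the displacement function of a finite generating set of $\Gamma$ has bounded sublevel sets~\cite{ks2}. By~\cite{cl} this is the case when $X$ is finite dimensional and $\Gamma$ fixes no point of $X\cup\partial_\infty X$. A fixed point in $X$ gives a constant harmonic map. Hence, under the hypotheses of Theorem~\ref{A}, harmonic maps exist for every metric on $M$. From now on $f$ is harmonic.

Let $(\sn r,\md r)$ be $(r,r^2/2)$ if $\kappa=0$, and $(\sinh r,\cosh r)$ if $\kappa=-1$. The next lemma is a variant of~\cite[Prop.~2.2]{gs}.

\begin{lemma}\label{radial}
Let $p\in X$ and $r=d(f,p)$. Then $\Delta\md r\ge e\sn' r$. Equality holds on the preimage of any open ball about $p$ which is isometric to a ball about the apex of a $\kappa$-cone. Moreover
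\begin{equation}\label{lap}
\Delta\frac{r^2}{2}\ge e\ \text{ on }\tM,\qquad \Delta\frac{r^2}{2}\ge e+\frac{|\kappa|}{4}r^2e'\ \text{ on }\{r<1\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi\ge0$ be smooth with small support. For small $s>0$, move $f(x)$ along $[p,f(x)]$ to distance $r_s=r-s\varphi\sn r$ from $p$, and extend this modification equivariantly. Comparison angles at $p$ do not increase. By the law of cosines, the new energy density is at most
$$|\nabla r_s|^2+\left(\frac{\sn r_s}{\sn r}\right)^2(e-|\nabla r|^2).$$
The derivative of this expression at $s=0$ is $-2(\langle\nabla\md r,\nabla\varphi\rangle+\varphi e\sn' r)$, which gives the inequality. In a cone the expression is exact and $s$ may have either sign, which gives equality. For $\kappa=-1$ the chain rule yields $\Delta r^2/2\ge e+(r\coth r-1)(e-|\nabla r|^2)$. Finally $e-|\nabla r|^2\ge e'$, and $r\coth r-1\ge r^2/4$ for $r<1$.
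\end{proof}

Any four points of $X$ satisfy Reshetnyak's inequality
$$|d^2(p,q')+d^2(p',q)-d^2(p,q)-d^2(p',q')|\le2\,d(p,p')\,d(q,q'),$$
which Berg and Nikolaev~\cite{bn} interpret as a Cauchy--Schwarz inequality. Let $f,f'$ be Lipschitz maps with pull-back tensors $\pi,\pi'$, and let $D(x,y)=\frac12d^2(f(x),f'(y))$. Taking difference quotients, we see that the distribution $d_xd_yD$ is locally bounded and that almost everywhere
\begin{equation}\label{cs}
|d_xd_yD(v,w)|\le\pi_x(v,v)^{1/2}\,\pi'_y(w,w)^{1/2}.
\end{equation}

We write $\mathcal A$ for the class $W^{1,2}\cap L^\infty$. It is stable under products and under composition with smooth functions. A {\it test tensor} is a compactly supported tensor of class $\mathcal A$. A set is {\it polar} if its $W^{1,2}$-capacity is zero, and {\it quasi-everywhere} means outside a polar set. We use three classical facts~\cite[Ch.~5, 6 and 9]{ah}.
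\begin{enumerate}
\item[(S1)] Quasi-every point is a Lebesgue point of a given function of class $\mathcal A$. We always use its Lebesgue value there.
\item[(S2)] A set of $\sigma$-finite $(m-2)$-dimensional Hausdorff measure is polar.
\item[(S3)] A test function on an open set $U$ which vanishes quasi-everywhere on a closed subset $Y$ is the $W^{1,2}$-limit of a uniformly bounded sequence in $C_c^\infty(U-Y)$.
\end{enumerate}

\subsection{Curvature of a degenerate metric}

For any symmetric $2$-tensor $\pi$, define the distributions
\begin{align*}
\Theta_{ijk}&=\tfrac12(\nabla_i\pi_{jk}+\nabla_j\pi_{ik}-\nabla_k\pi_{ij}),\\
\Lambda(\pi)_{ijkl}&=\nabla_i\Theta_{jkl}-\nabla_j\Theta_{ikl}+\pi(R^M(E_i,E_j)E_k,E_l).
\end{align*}
Both are linear in $\pi$, and $\nabla_i\pi_{jk}=\Theta_{ijk}+\Theta_{ikj}$. This identity and the symmetry $\Theta_{ijk}=\Theta_{jik}$ show that $\Lambda(\pi)$ has the symmetries of a curvature tensor. If $H$ is a symmetric bilinear map with values in a space with a scalar product, we put
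$$(H\wedge H)_{ijkl}=\langle H_{jk},H_{il}\rangle-\langle H_{ik},H_{jl}\rangle.$$
For a smooth function $u$ and $\pi=du\otimes du$, one has $\Theta_{ijk}=(\nabla du)_{ij}u_k$ and
\begin{equation}\label{flat}
\Lambda(du\otimes du)=\nabla du\wedge\nabla du.
\end{equation}
By approximation this remains true for Lipschitz functions of class $W^{2,2}$.

\begin{defi}
Let $\pi\ge0$ be of class $\mathcal A$ on an open set $U$. A {\rm Hessian datum} for $\pi$ is a pair $(A,H)$, where $A$ is a measurable field of linear maps $T_xU\to\R^N$ and $H$ is a square integrable field of symmetric bilinear maps $T_xU\times T_xU\to\R^N$, such that almost everywhere
$$\pi=A^*A,\qquad\Theta_{ijk}=\langle H_{ij},AE_k\rangle,\qquad H(v,w)\in\im A\ \text{ whenever }Aw=0.$$
Its {\rm defect} is the distribution $S=\Lambda(\pi)-H\wedge H$.
\end{defi}

The defect is the sum of an integrable tensor and of first derivatives of a square integrable one. Thus $S(T)$ makes sense for every test $4$-tensor $T$, and is continuous under uniformly bounded convergence in $W^{1,2}$. Let $P$ be the orthogonal projection onto the image of $\pi$. It is usually not of class $\mathcal A$, but it is the pointwise limit, as $\eps\to0$, of the tensors $P_\eps=\pi(\pi+\eps^2)^{-1}$, which are.

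\begin{lemma}\label{kernel}
Let $S$ be the defect of a Hessian datum and let $T$ be a test tensor. If $P_\eps$ acts on any one of the four indices of $T$, then $S(P_\eps T)\to S(T)$ as $\eps\to0$. Consequently
\begin{equation}\label{iter}
S(T)=\lim_{\eps_1\to0}\cdots\lim_{\eps_4\to0}S\big((P_{\eps_1}\otimes\cdots\otimes P_{\eps_4})T\big),
\end{equation}
and $S(T)=0$ if $P^{\otimes4}T=0$ almost everywhere.
\end{lemma}

\begin{proof}
By the symmetries of $S$, we may assume that $P_\eps$ acts on the last index and that $T$ is skew in the first two. Let $L=1-P_\eps=\eps^2(\pi+\eps^2)^{-1}$ and $H_i=H(E_i,\cdot)$. Write $T_{ijk}$ for the vector $T_{ijkl}E_l$. By definition,
\begin{align*}
S(LT)=&-2\int\big\langle H_{jk},\,(H_iL+A\nabla_iL)T_{ijk}+AL\,\nabla_iT_{ijk}\big\rangle\\
&+\int\big\langle AR^M(E_i,E_j)E_k,\,AL\,T_{ijk}\big\rangle.
\end{align*}
Since $\|AL\|\le\eps/2$, only the term containing $H_iL+A\nabla_iL$ needs attention. We have $\nabla_i\pi=H_i^*A+A^*H_i$ and $\nabla_iL=-\eps^{-2}L(\nabla_i\pi)L$, so that
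$$H_iL+A\nabla_iL=\eps^2(AA^*+\eps^2)^{-1}H_iL-\eps^{-2}(AL)H_i^*(AL).$$
The right-hand side is bounded by $\frac54\|H_i\|$. At each point $\|AL\|=O(\eps^2)$, so its second term tends to $0$. Its first term tends to the component of $H_i$ which maps $\ker A$ to $(\im A)^\perp$, and this component is zero by assumption. We conclude by dominated convergence.
\end{proof}

\subsection{The Ricci inequality}

For a $2$-tensor $s$ we put $\hat s=E_i\otimes s\otimes E_i$. The Ricci contraction of $S$ is defined by $\Ric_S(s)=S(\hat s)$.

\begin{prop}\label{ricci}
The pull-back tensor of a harmonic map is of class $\mathcal A$. It has a Hessian datum $(A,H)$ with $A=\pi^{1/2}$ and $\tr H=0$, whose defect $S$ satisfies
$$\Ric_S\le-\frac{|\kappa|}{2}\,e'\pi .$$
In particular $\Ric_S$ is a finite measure with values in the nonpositive quadratic forms. It vanishes on polar sets, and $\Ric_S(s)=\int\langle s,d\Ric_S\rangle$ for every $s$ of class $\mathcal A$.
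\end{prop}

As in the regularity theory of Korevaar and Schoen~\cite{ks1}, we compare $f$ with its images under flows. We use~\eqref{cs} to keep track of all the components of $H$.

\begin{proof}
{\it Step 1: variations of the source.} Let $Z$ be a smooth vector field on $M$, with flow $\phi^t$. A change of variables shows that $\mathcal E(f\circ\phi^t)$ is smooth in $t$. It is minimal at $t=0$, where its derivative is $\int\tr\mathcal L_Z\pi=-2\int\Theta(E_i,E_i,Z)$. Hence $\Theta_{iik}=0$, and
$$\mathcal E(f\circ\phi^t)-\mathcal E(f)=t^2q(Z)+O(t^3),\qquad q(Z)=\tfrac12\int\tr\mathcal L_Z\mathcal L_Z\pi .$$
For every symmetric tensor $\pi$ one has the identity
\begin{equation}\label{second}
q(Z)=-\Lambda(\pi)(\widehat{Z\otimes Z})+\int 2\Theta(E_i,Z,\nabla_iZ)+\pi(\nabla_iZ,\nabla_iZ)-\Theta(E_i,E_i,\nabla_ZZ).
\end{equation}
Indeed, if $\pi=du\otimes du$, then $q(Z)=\int|d(Zu)|^2-\Delta u\cdot ZZu$, and~\eqref{second} follows from~\eqref{flat}. Such tensors span the space of smooth symmetric tensors, for instance by Nash's embedding theorem. The identity extends to distributions by continuity.

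{\it Step 2: the two-point function.} Choose vector fields $Z_1,\dots,Z_\ell$ which span $TM$ at every point. Let $Z=\sum\zeta_aZ_a$, where $\zeta$ ranges over a ball of $\R^\ell$. For small $t>0$ the map $(x,\zeta)\mapsto(x,\phi^tx)$ is a submersion to $\tM\times\tM$, so we can pull back distributions by it. In this step all objects are distributions in $(x,\zeta)$, and integrals are taken in $x\in M$.

Let $D(x,y)=\frac12d^2(f(x),f(y))$ and $\pi_t=(\phi^t)^*\pi$. Evaluating at $(x,\phi^tx)$, put
$$D_t=D,\qquad a_t=d_xD,\qquad C_t(v,w)=-d_xd_yD(v,d\phi^tw).$$
The chain rule, \eqref{lap} and~\eqref{cs} give
\begin{gather}
da_t(v,w)=C_t(v,w)-C_t(w,v),\qquad {\rm div}\,a_t\ge e+\tfrac{|\kappa|}2D_te'-\tr C_t,\label{chain}\\
2C_t(v,w)\le\pi(v,v)+\pi_t(w,w).\label{block}
\end{gather}
By~\eqref{block}, the symmetric tensor $K_t(v,w)=(\pi+\pi_t)(v,w)-C_t(v,w)-C_t(w,v)$ is nonnegative. Integrating the inequality in~\eqref{chain}, we get
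\begin{equation}\label{K}
\int\tr K_t+|\kappa|D_te'\le\mathcal E(f\circ\phi^t)-\mathcal E(f)=t^2q(Z)+O(t^3).
\end{equation}
In particular $K_t/t\to0$.

We claim that $a_t/t\to-\pi(Z,\cdot)$. In a chart, the functions $U_t(x,h)=t^{-2}D(x,x+th)$ converge in $L^1_{loc}$ to $\frac12\pi_x(h,h)$. Therefore
$$t^{-1}(d_xD)(x,x+th)=t\,d_xU_t-d_hU_t\longrightarrow-\pi_x(h,\cdot)$$
as distributions in $(x,h)$. The claim follows, because the maps $(x,\zeta)\mapsto(x,(\phi^tx-x)/t)$ converge smoothly to the submersion $(x,\zeta)\mapsto(x,Z(x))$.

Since $2(C_t-\pi)=\pi_t-\pi-K_t+da_t$, the tensors $(C_t-\pi)/t$ converge to $G=\frac12(\mathcal L_Z\pi-d(\pi(Z,\cdot)))$. Explicitly,
\begin{equation}\label{G}
G(v,w)=\Theta(w,Z,v)+\pi(\nabla_wZ,v).
\end{equation}
Let $W$ be a smooth field of endomorphisms of $TM$. Apply~\eqref{block} with $v=E_i+tWE_i$ and $w=E_i$, and sum over $i$. With $A=\pi^{1/2}$, this gives
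$$\tr K_t\ge2t\,(C_t-\pi)(WE_i,E_i)-t^2|AW|^2.$$
Insert this in~\eqref{K}, divide by $t^2$ and let $t$ tend to $0$:
\begin{equation}\label{dual}
q(Z)\ge\int2G(WE_i,E_i)-|AW|^2+\tfrac{|\kappa|}2e'\pi(Z,Z).
\end{equation}
Both sides are polynomials in $\zeta$, so~\eqref{dual} holds for each $\zeta$. As $Z_1$ is arbitrary, it holds for all smooth $Z$ and $W$.

{\it Step 3: duality.} By~\eqref{dual}, the linear form $W\mapsto\int G(WE_i,E_i)$ is bounded for the seminorm $\|AW\|_{L^2}$. By the Riesz theorem, $G(v,w)=\langle Av,\Xi_Zw\rangle$ for a square integrable field of endomorphisms $\Xi_Z$ with values in $\im A$. Taking the supremum over $W$ gives
\begin{equation}\label{Xi}
q(Z)\ge\int|\Xi_Z|^2+\tfrac{|\kappa|}2e'\pi(Z,Z).
\end{equation}
Now let $Z$ run through local frames in~\eqref{G}. We find that $\Theta_{ijk}=\langle H_{ij},AE_k\rangle$ for a square integrable $H$ with values in $\im A$, and that $\Xi_Zw=H(w,Z)+A\nabla_wZ$. In particular $\nabla\pi\in L^2$. Since $\Theta$ determines $H$, the tensor $H$ is symmetric and $\tr H=0$. So $(A,H)$ is a Hessian datum, and~\eqref{second} becomes
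$$q(Z)=-\Ric_S(Z\otimes Z)+\int|\Xi_Z|^2.$$
Comparison with~\eqref{Xi} proves the inequality of the proposition on the tensors $Z\otimes Z$. Every smooth positive definite tensor is a finite sum of such tensors, so the inequality holds in general.

If $Y$ is compact and polar, there are smooth functions $0\le\varphi_j\le1$, equal to $1$ on $Y$, which tend to $0$ in $W^{1,2}$. Then $\Ric_S(\varphi_jg)\to0$, so the measure $\Ric_S$ vanishes on $Y$. The last assertion follows by mollifying $s$ and using (S1).
\end{proof}

\section{The Gauss equation in a polyhedron}\label{s3}

In this section $X$ satisfies (P). After subdividing, we assume that $X$ is simplicial.

\subsection{Tangential and normal components}

A $k$-simplex $\sigma$ lies in a linear space $V_\sigma$. This is the Euclidean space $\R^k$ if $\kappa=0$. If $\kappa=-1$ it is the Minkowski space $\R^{k,1}$, and $\sigma$ lies in the hyperboloid. Let $N_\sigma$ be the Euclidean cone over the link of $\sigma$. It is a $\cat(0)$ space; we denote by $|z|$ the distance from a point $z$ to its apex. By~\cite[I.5, I.7]{bh}, near a point of the open simplex $\sigma^\circ$ the space $X$ is identified with a subset of $V_\sigma\times N_\sigma$, with coordinates $(y,z)$, in such a way that
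\begin{equation}\label{model}
4\sn^2\frac{d((y,z),(y',z'))}2=\langle y-y',y-y'\rangle+d(z,z')^2.
\end{equation}
This subset is open in $V_\sigma\times N_\sigma$ if $\kappa=0$, and open in $\{\langle y,y\rangle+|z|^2=-1\}$ if $\kappa=-1$. If $\sigma$ is a face of $\tau$, then $V_\tau$ is the orthogonal sum of $V_\sigma$ and a Euclidean space, and on $\tau$ the coordinate $y$ is the projection to $V_\sigma$.

Near a point of $f^{-1}(\sigma^\circ)$ we write $f=(y,z)$, or $f=(y^\sigma,z^\sigma)$. The space $X$ is a $\kappa$-cone near each $p\in\sigma^\circ$, so the equality case of Lemma~\ref{radial} applies to all nearby points $p$ of $\sigma^\circ$. Since $\md d(f,p)$ equals $\frac12(|y-p|^2+|z|^2)$ or $-\langle y,p\rangle$, according to the value of $\kappa$, we obtain
\begin{equation}\label{eqy}
\Delta y=|\kappa|\,e\,y.
\end{equation}
Hence $y$ is locally of class $W^{2,q}$ for all $q<\infty$. By~\eqref{model} we have $\pi=\langle dy,dy\rangle+\pi_z$, where $\pi_z\ge0$ is the pull-back tensor of $z$. By Proposition~\ref{ricci}, $\pi_z$ is locally of class $\mathcal A$. Lemma~\ref{radial} and~\eqref{eqy} also give
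\begin{equation}\label{eqz}
\Delta\frac{|z|^2}2=\tr\pi_z+|\kappa|\,e\,|z|^2.
\end{equation}

\begin{lemma}\label{rank}
The tensor $\pi_z$ has rank at most $1$ quasi-everywhere on the set $Y=\{|z|=0\}$.
\end{lemma}

\begin{proof}
Let $x\in Y$ be a Lebesgue point of $\pi_z$, with value $\pi_0$. In normal coordinates at $x$, the functions $\rho_t(v)=|z(tv)|/t$ are uniformly Lipschitz. Let $\rho$ be one of their limits as $t\to0$. From $|d|z|(v)|^2\le\pi_z(v,v)$ we get $|d\rho(v)|^2\le\pi_0(v,v)$ almost everywhere, and so $\rho(v)^2\le\pi_0(v,v)$. From~\eqref{eqz} we get $\Delta\rho^2=2\tr\pi_0$. The function $\rho(v)^2-\pi_0(v,v)$ is thus harmonic and nonpositive, and it vanishes at the origin. It is therefore identically zero. It follows that every direction along which $Y$ accumulates at $x$ lies in $\ker\pi_0$.

Suppose that $\pi_0$ has rank at least $2$. In a fixed chart, there are then a rational $(m-2)$-plane $\Pi$ and an integer $j$ such that ${\rm dist}(x'-x,\Pi)\le|x'-x|/2$ for all $x'\in Y$ with $|x'-x|<1/j$. For given $\Pi$ and $j$, the points $x\in Y$ with this property locally form a Lipschitz graph over a subset of $\Pi$. The lemma now follows from (S1) and (S2).
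\end{proof}

\subsection{No curvature concentrates on the skeleta}

We use repeatedly the fact that the gradient of a Sobolev function vanishes almost everywhere on each of its level sets. By separability, only countably many sets $f^{-1}(\sigma^\circ)$ are nonempty. Almost everywhere on such a set, we define
$$df=dy^\sigma,\qquad B=\nabla dy^\sigma-|\kappa|\,\pi\otimes y^\sigma.$$
Almost everywhere on this set, $\pi_z$ and $\nabla\pi_z$ vanish. If $\kappa=-1$ we also have $\langle y,y\rangle=-1$ there, hence $\langle dy,y\rangle=0$ and $\langle\nabla dy,y\rangle=-\pi$. Thus $df$ and $B$ take values in the tangent space of $\sigma$, on which the scalar product is positive definite. Using~\eqref{eqy}, we get
\begin{equation}\label{Bprop}
\Theta_{ijk}=\langle B_{ij},df(E_k)\rangle,\qquad\tr B=0,\qquad\nabla dy^\sigma\wedge\nabla dy^\sigma=B\wedge B+\kappa\,\pi\wedge\pi .
\end{equation}

\begin{theorem}\label{gauss}
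The function $|B|$ is square integrable on $M$, and, as distributions,
$$\Lambda(\pi)=B\wedge B+\kappa\,\pi\wedge\pi.$$
\end{theorem}

\begin{proof}
Let $O_k\subset\tM$ be the open set of points whose image lies in an open simplex of dimension at least $k$. We prove, by descending induction on $k$, that $|B|\in L^2_{loc}(O_k)$ and that the equation holds on $O_k$. For large $k$ this set is empty.

Assume the statement for $k+1$. Let $\sigma$ be a $k$-simplex and let $U$ be a small neighborhood of a point of $f^{-1}(\sigma^\circ)$. Write $f=(y,z)$ on $U$, and let $Y=\{|z|=0\}$. Then $U-Y\subset O_{k+1}$.

By Proposition~\ref{ricci}, the full trace $\Lambda(\pi)_{ijji}$ is a finite measure on $U$. By induction, its restriction to $U-Y$ has density $-|B|^2+\kappa(e^2-|\pi|^2)$. Hence $|B|\in L^2(U-Y)$. On $Y$, the function $|B|$ is square integrable because $y$ is of class $W^{2,2}$. So $|B|\in L^2(U)$.

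Next we construct a Hessian datum $(A_z,H_z)$ for $\pi_z$. On $Y$ we take $(0,0)$. If $\sigma$ is a proper face of $\tau$, then near $U\cap f^{-1}(\tau^\circ)$ we have $y^\tau=(y,w)$, where $w$ takes values in a Euclidean space. On $U\cap f^{-1}(\tau^\circ)$ we take $(A_z,H_z)=(dw,\nabla dw)$. Let us check the required properties.
\begin{itemize}
\item Almost everywhere on this set, the tensors $\pi_z$ and $\langle dw,dw\rangle$ agree, and hence so do their first derivatives. This gives the first two conditions.
\item Almost everywhere on the set where $dw$ has rank $r$, its minors of order $r+1$ have zero gradient. So $\nabla_v dw$ is tangent to the manifold of linear maps of rank $r$, which means that it maps $\ker dw$ into $\im dw$.
\item We have $|H_z|^2=|B|^2+\kappa|\pi|^2-\langle\nabla dy,\nabla dy\rangle$, which is integrable on $U$.
\end{itemize}
By~\eqref{flat} and~\eqref{Bprop}, the defect of this datum is
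$$S_z=\Lambda(\pi)-\nabla dy\wedge\nabla dy-H_z\wedge H_z=\Lambda(\pi)-B\wedge B-\kappa\,\pi\wedge\pi .$$
It vanishes on $U-Y$, and we must show that it vanishes on $U$.

Let $T$ be a test tensor on $U$ and let $P_\eps=\pi_z(\pi_z+\eps^2)^{-1}$. Let $T_{\eps,\eps'}$ be obtained by applying $P_\eps\otimes P_{\eps'}$ to the first two indices of $T$ and then skew-symmetrizing in these indices. By Lemma~\ref{kernel}, $S_z(T)$ is an iterated limit of the numbers $S_z(T_{\eps,\eps'})$. The tensor $T_{\eps,\eps'}$ vanishes wherever $\pi_z$ has rank at most $1$. By Lemma~\ref{rank}, it vanishes quasi-everywhere on $Y$. By (S3), $S_z(T_{\eps,\eps'})=0$.
\end{proof}

\section{Pluriharmonicity}\label{s4}

From now on $(M,J,\omega)$ is a closed K\"ahler manifold of complex dimension $n$, and $X$ is $\kappa$-admissible. Tensors are extended complex multilinearly. In holomorphic coordinates, put
$$\Omega=\Omega_f=i\,\pi_{a\bar b}\,dz_a\wedge d\bar z_b,\qquad Q=\pi_{ab}\,dz_a\otimes dz_b .$$
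These tensors do not depend on the K\"ahler metric. The form $\Omega$ is bounded and semipositive, with kernel $\ker\pi\cap J\ker\pi$. We normalize $\omega=i\,g_{a\bar b}\,dz_a\wedge d\bar z_b$, so that $e=2\tr_\omega\Omega$ and $\Delta u=2\tr_\omega\ddb u$.

\subsection{The Siu--Sampson formula}

\begin{prop}\label{siu}
For every equivariant harmonic map $f:\tM\to X$, the form $\Omega$ is closed and the tensor $Q$ is holomorphic. If $\kappa=-1$, then $\Omega\wedge\Omega=0$.
\end{prop}

\begin{proof}
Let $(\xi_a)$ be a local unitary frame of $T^{1,0}M$. For the first two assertions it suffices to prove that
\begin{equation}\label{goal}
\Theta(\xi_a,\bar\xi_b,\cdot)=0\quad\text{for all }a,b.
\end{equation}
Indeed, $\nabla_{\bar c}\pi_{ab}=\Theta_{\bar cab}+\Theta_{\bar cba}$ then vanishes, and $\nabla_c\pi_{a\bar b}=\Theta_{ca\bar b}$ is symmetric in $a$ and $c$. For $n=1$, equation~\eqref{goal} is the identity $\Theta_{iik}=0$, so we assume $n\ge2$.

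The tensor $T=\re\sum\xi_a\otimes\xi_b\otimes\bar\xi_b\otimes\bar\xi_a$ is globally defined and parallel, and $R^M(\xi_a,\xi_b)=0$. Hence
\begin{equation}\label{zero}
\Lambda(\pi)(T)=0.
\end{equation}
If $H$ is trace-free with values in a Euclidean space, then $\langle H\wedge H,T\rangle=-\sum|H_{a\bar b}|^2$.

{\it Case (P).} Let $\lambda_1,\dots,\lambda_n\ge0$ be the eigenvalues of $(\pi_{a\bar b})$. Theorem~\ref{gauss} turns~\eqref{zero} into
$$\int_M\sum_{a,b}|B_{a\bar b}|^2+|\kappa|\sum_{a\ne b}\lambda_a\lambda_b=0.$$
Together with~\eqref{Bprop}, this proves all the assertions.

{\it Case (D).} Let $(A,H)$ and $S$ be given by Proposition~\ref{ricci}. The projection $P$ is defined at every Lebesgue point of $\pi$, and has rank $r\le3$ there. For a $4$-tensor $T'$, let $T'^\natural$ be its orthogonal projection to the space of algebraic curvature tensors, and put
$$s(T')=4\Ric(T'^\natural)-\scal(T'^\natural)\,g.$$
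Two curvature tensors on a space of dimension at most $3$ satisfy
$$\langle R,R'\rangle=4\langle\Ric R,\Ric R'\rangle-\scal R\,\scal R'.$$
So if $T'=P^{\otimes4}T'$, then $P^{\otimes4}\big(T'-\widehat{s(T')}\big)^\natural=0$. By Lemma~\ref{kernel}, every test tensor with $T'=P^{\otimes4}T'$ therefore satisfies $S(T')=\Ric_S(s(T'))$. We apply this to the tensors which appear in~\eqref{iter}. As $\Ric_S$ vanishes on polar sets, dominated convergence gives
$$S(T)=\int\big\langle s(P^{\otimes4}T),d\Ric_S\big\rangle.$$
In the same way, Lemma~\ref{kernel} applied to the two middle indices shows that $\Ric_S=P\Ric_SP$ as measures. Hence $S(T)=\int\langle\theta,d\Ric_S\rangle$, where $\theta=P\,s(P^{\otimes4}T)\,P$.

Let us compute $\theta$. Put $J_P=PJP$. If $r\ge2$, this skew endomorphism has eigenvalues $\pm ic$ with $0\le c\le1$, and its other eigenvalues are zero. If $r\le1$ it vanishes, and we put $c=0$. The Hermitian tensor $h=\sum P\xi_a\otimes P\bar\xi_a$ equals $\frac12(P-iJ_P)$. Since the Bianchi identity is automatic in dimension at most $3$,
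$$(P^{\otimes4}T)^\natural_{ijkl}=\tfrac12\re(h_{il}h_{jk}-h_{jl}h_{ik}).$$
The Ricci contraction of this tensor is $\frac12\re((\tr h)h-h^2)=\frac18((r-1)P+J_P^2)$. Therefore
$$\theta=\tfrac12\big((r-1)P+J_P^2\big)-\tfrac18\big(r(r-1)-2c^2\big)P.$$
Thus $\theta=0$ if $r\le1$, and $\theta=\frac{1-c^2}4P$ if $r=2$. If $r=3$, the eigenvalues of $\theta$ on $\im P$ are $\frac{1-c^2}4$, $\frac{1-c^2}4$ and $\frac{1+c^2}4$. In all cases $\theta\ge0$, and $\theta=0$ only if $\im P$ is contained in a complex line. By~\eqref{zero} and Proposition~\ref{ricci},
$$\int_M\sum_{a,b}|H_{a\bar b}|^2=S(T)\le-\frac{|\kappa|}2\int_Me'\langle\pi,\theta\rangle\le0.$$
This proves~\eqref{goal}. If $\kappa=-1$, it also shows that at almost every point $e'=0$ or $\theta=0$. In both cases $\im P$ lies in a complex line, so $\Omega\wedge\Omega=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{A}}

We assume the hypotheses of Theorem~\ref{A}, and $f$ is any equivariant harmonic map.

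\begin{lemma}\label{psh}
For every $p\in X$ one has $\ddb\,\frac12d^2(f,p)\ge\Omega$.
\end{lemma}

\begin{proof}
Let $\omega'$ be a K\"ahler form cohomologous to $\omega$, and let $f'$ be harmonic for $\omega'$. Up to a constant factor, $\mathcal E_\omega(f)$ equals $\int\Omega_f\wedge\omega^{n-1}$. The forms $\Omega_f$ and $\Omega_{f'}$ are closed, so
$$\mathcal E_{\omega'}(f)=\mathcal E_\omega(f)\le\mathcal E_\omega(f')=\mathcal E_{\omega'}(f').$$
Thus $f$ is harmonic for $\omega'$ as well. By~\eqref{lap}, the current $\eta=\ddb\,\frac12d^2(f,p)-\Omega$ satisfies $\eta\wedge\omega'^{\,n-1}\ge0$.

Fix a chart, a point of it which we take as origin, and a positive definite Hermitian form $b(z)$. Near the origin, $\omega$ has a potential $\rho$ which is comparable to $|z|^2$. Replace $\rho$ by a regularized maximum of $\rho$ and $\eps(1+b)$, with $\eps$ small. This gives a form $\omega'$ as above which equals $\eps\,\ddb b$ near the origin. Since the point was arbitrary, $\eta\wedge(\ddb b)^{n-1}\ge0$ on the whole chart. This holds for every $b$, so $\eta\ge0$.
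\end{proof}

Being closed and bounded, $\Omega$ is locally of the form $\ddb\psi$ with $\psi$ continuous. For a holomorphic map $\iota$ from a complex manifold to $M$ or $\tM$, we define $\iota^*\Omega=\ddb(\psi\circ\iota)$. This closed current represents the class $\iota^*[\Omega]$. If $C$ is such that $\Omega\le C\omega$, then
\begin{equation}\label{restr}
\Omega_{f\circ\iota}\le\iota^*\Omega\le C\iota^*\omega .
\end{equation}
The second inequality holds because continuous plurisubharmonic functions pull back to plurisubharmonic functions. For the first, work in a chart of $M$. By Fubini's theorem, $\Omega_{f\circ(\iota+v)}=\ddb\,\psi(\iota+v)$ for almost every small vector $v$. Now let $v$ tend to $0$, and use the lower semicontinuity of directional energies under uniform convergence.

Let $\iota$ be a holomorphic disc in $\tM$ and let $u=f\circ\iota$. By Lemma~\ref{psh}, the function $\frac12d^2(f,p)-\psi$ is plurisubharmonic. With~\eqref{restr}, this gives $\Delta\frac12d^2(u,p)\ge e_u$ for all $p\in X$, where $e_u$ is the energy density of $u$.

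On a smaller disc, let $u'$ be the energy minimizing map with the same boundary values as $u$~\cite{ks1}. It is locally Lipschitz, and satisfies the same inequality by the proof of Lemma~\ref{radial}. By~\eqref{cs}, the function $D(x,y)=\frac12d^2(u(x),u'(y))$ satisfies
$$\sum_i(\partial_{x_i}+\partial_{y_i})^2D\ge e_u(x)+e_{u'}(y)-2\sqrt{e_u(x)e_{u'}(y)}\ge0.$$
As $D$ is continuous, its restriction to the diagonal is subharmonic. This restriction has zero boundary values, so $u=u'$. Hence $u$ is harmonic, which proves Theorem~\ref{A}.\qed

\section{K\"ahler groups and K\"ahler manifolds}\label{s5}

\subsection{Producing fibrations}

We prove Theorem~\ref{B}. In both cases of the theorem the orbits are discrete. Indeed, in a complex with finitely many shapes, a point of $\Gamma p$ close to $p$ lies in the same open cell as $p$, and a cell has finitely many symmetries. Let $f$ be an equivariant harmonic map; it is not constant. If $n=1$ we take $F={\rm id}$, so assume $n\ge2$. By Proposition~\ref{siu}, $\pi$ has rank at most $2$ almost everywhere, and its kernel is a complex hyperplane where the rank is $2$.

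\begin{lemma}\label{hyp}
There is a Lipschitz map $h$ from $M$ to $\R$ or $\R^2$ such that $dh$ vanishes on $\ker\pi$ almost everywhere, and such that uncountably many fibers of $h$ contain a compact complex hypersurface.
\end{lemma}

\begin{proof}
The components of $h$ will be of the form $h_p=d(f,\Gamma p)$ with $p\in X$. These functions descend to $M$ and have the first property.

{\it First case: $\pi$ has rank $2$ on a set of positive measure.} For $p\in X$, let $\delta(p)>0$ be the distance from $p$ to $\Gamma p-\{p\}$. Choose $\delta_0>0$ and a set $K\subset\tM$ of positive measure on which $\pi$ has rank $2$ and $\delta\circ f\ge\delta_0$, and such that $f(K)$ has diameter less than $\delta_0/2$. Let $(p_j)$ be a dense sequence in $f(K)$. On $K$ we have $h_{p_j}=d(f,p_j)$, and hence
$$d(f(x),f(x'))=\sup_j|h_{p_j}(x)-h_{p_j}(x')|\qquad(x,x'\in K).$$
It follows that $\pi(v,v)^{1/2}=\sup_j|dh_{p_j}(v)|$ almost everywhere on $K$; see~\cite[\S3]{ak}. So for some $j$ and $k$, the map $h=(h_{p_j},h_{p_k})$ has rank $2$ on a set of positive measure.

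At almost every point where $h$ has rank $2$, the kernel of $dh$ equals $\ker\pi$ and is a complex hyperplane. By slicing and the coarea formula~\cite[3.2, 4.3]{federer}, for almost every $t\in\R^2$ the fiber $h^{-1}(t)$ has finite $\mathcal H^{2n-2}$-measure and carries a closed integral current with complex tangent spaces. This current is nonzero for a set of $t$ of positive measure. Harvey and Shiffman~\cite{hs} proved that a closed rectifiable current of bidimension $(k,k)$ whose support is $\mathcal H^{2k+1}$-negligible is an integral combination of complex subvarieties. This settles the first case.

{\it Second case: $\pi$ has rank at most $1$ almost everywhere.} Then $Q$ is a nonzero holomorphic tensor of rank at most $1$. Its square roots form a compact analytic subset of the cotangent bundle. Resolving a component which dominates $M$, we obtain a closed K\"ahler manifold $M'$, a generically finite map $\nu:M'\to M$, and a holomorphic $1$-form $\alpha$ with $\alpha^2=\nu^*Q$. On the universal cover $\widetilde{M'}$, let $u$ be a primitive of $2\re\alpha$ and let $f'$ be the map induced by $f$. The function $u$ is onto $\R$, since $\re\alpha$ has a nonzero period. The maps $f$ and $f'$ have the same image.

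The pull-back tensor of $f'$ is the continuous tensor $du\otimes du$. Hence $f'$ maps any piecewise $C^1$ path to a path of length at most $\int|du|$. As the level sets of $u$ are real analytic, $f'$ is constant on their connected components.

We now use Simpson's Lefschetz theorem (\cite{simpson}; see~\cite{py} for the K\"ahler setting). It states that either $\alpha$ is pulled back by a holomorphic map with connected fibers from $M'$ to a Riemann surface, or all level sets of $u$ are connected.

Suppose that the first alternative holds. Take $h=h_p$ with $p\in f(\tM)$. This function is not constant, because $f(\tM)$ is connected and $\Gamma p$ is discrete. The function $h\circ\nu$ is constant on the fibers of $M'$, and all but finitely many of these fibers map onto hypersurfaces of $M$. So $h$ has the required property.

Suppose that the second alternative holds. Then $f'=\gamma\circ u$ for a map $\gamma:\R\to X$. Each level set of $u$ contains a point where $du\ne0$ and $\nu$ is a local biholomorphism. Working near such points, we see that $\gamma$ is $1$-Lipschitz. Since $u$ is pluriharmonic, \eqref{lap} also shows that $k(t)=d^2(\gamma(t),\gamma(t_0))$ satisfies $k''\ge2$, for every $t_0$. The function $k(t)-(t-t_0)^2$ is then convex and nonpositive, and it vanishes at $t_0$. So it is zero. Thus $f(\tM)=\gamma(\R)$ is an invariant geodesic line, contrary to our hypothesis.
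\end{proof}

Since $H^2(M,\mathbb Z)$ is countable, there are irreducible hypersurfaces $D_1,D_2,D_3$ which lie in distinct fibers of $h$ and have the same class $[D]$. This class is nonzero in real cohomology, and $[D]^2=0$.

We construct the fibration by an argument of Totaro~\cite{totaro}. Let $\widehat D_3$ be a resolution of $D_3$. If ${\rm Alb}(\widehat D_3)\to{\rm Alb}(M)$ is onto, the kernel of ${\rm Pic}^0(M)\to{\rm Pic}^0(\widehat D_3)$ is finite. It contains $\mathcal O(D_1-D_2)$, so multiples of $D_1$ and $D_2$ are two fibers of a holomorphic map $M\to\mathbb P^1$. Otherwise, we map $M$ to the quotient of ${\rm Alb}(M)$ by the image of ${\rm Alb}(\widehat D_3)$. In both cases we have a nonconstant holomorphic map to a K\"ahler manifold which contracts $D_3$.

Let $\beta$ be the pull-back of a K\"ahler form by this map. Then $[\beta][D][\omega]^{n-2}=0$ and $[\beta]^2[\omega]^{n-2}\ge0$. By the Hodge index theorem, $[\beta]$ is proportional to $[D]$. So $\beta\wedge\beta=0$ and the image of the map is a curve. Let $F:M\to\Sigma$ be its Stein factorization.

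For every smooth function $\varphi$ on the target of $h$, the current $\varphi(h)\,\Omega$ is closed. Indeed, $\Omega$ is closed and $dh$ vanishes on $\ker\Omega$, which has real codimension at most $2$. Write $1=\varphi_1+\varphi_2$, where $\varphi_i$ vanishes near $h(D_i)$. The class $[\beta]$ has a representative supported in any given neighborhood of $D_i$, so $\int\varphi_i(h)\,\Omega\wedge\beta\wedge\omega^{n-2}=0$. Adding these two equalities, we get $\Omega\wedge\beta=0$ almost everywhere. This means that $\pi$ vanishes on $\ker dF$ almost everywhere. Therefore $f$ is constant on each component of the preimage in $\tM$ of a smooth fiber of $F$.

Give $\Sigma$ the orbifold structure defined by the multiple fibers. The kernel $N$ of the surjection $\Gamma\to\pi_1^{orb}(\Sigma)$ is the image of the fundamental group of any smooth fiber~\cite{py}. Being normal, $N$ preserves each of the components just considered. So it fixes $f(\tM)$ pointwise.

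Finally, for any $n$, the group $\Gamma/N$ acts non-elementarily on the fixed point set of $N$, which is a complete $\cat(-1)$ space. It is thus not virtually Abelian, and $\Sigma$ is hyperbolic. This proves Theorem~\ref{B}.\qed

\begin{proof}[Proof of Corollary~\ref{C}]
The group is hyperbolic. It is not virtually cyclic, since its finite index subgroups have even first Betti number. So the action is non-elementary and Theorem~\ref{B} applies. The kernel $N$ is finite because it fixes a point. A finite index subgroup is then a central extension of a surface group by a finite group. Such an extension splits over any covering whose degree is a multiple of the order of that finite group.
\end{proof}

\subsection{Stein universal covers}

We prove Theorem~\ref{D}. Let $K$ be the finite complex in the statement and let $X$ be its universal cover. An equivariant harmonic map $f:\tM\to X$ induces a homotopy equivalence $\bar f:M\to K$. Let $\chi:K\to M$ be a Lipschitz homotopy inverse.

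Let $V\subset M$ be an irreducible subvariety of dimension $k\ge1$, and let $\iota:V'\to M$ be a resolution of $V$. Then
$$\int_{V'}(\chi\circ\bar f\circ\iota)^*\omega^k=\int_V\omega^k>0.$$
So the Lipschitz map $\chi\circ\bar f\circ\iota$ has rank $2k$ on a set of positive measure. On this set $\Omega_{f\circ\iota}$ is positive definite. Wedge products of bounded closed forms compute cup products. Hence~\eqref{restr} gives, for all $t\ge0$,
$$\int_V([\Omega]+t[\omega])^k\ge\int_{V'}\Omega_{f\circ\iota}^k>0.$$
Demailly and P\u aun~\cite{dpaun} proved that a real $(1,1)$-class which satisfies these inequalities for all $V$ and all $t\ge0$ is K\"ahler. So there is a continuous function $\varphi$ on $M$ such that $\Omega+\ddb\varphi$ is a K\"ahler form. By Lemma~\ref{psh}, the continuous function $\frac12d^2(f,p)+\varphi$ is strictly plurisubharmonic on $\tM$. It is an exhaustion, since $f$ is a quasi-isometry. A manifold which carries such a function is Stein~\cite{nara}.\qed

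\section{Comments}\label{s6}

The bound $3$ on the dimension is sharp in Theorems~\ref{A} and~\ref{B}. Let $M$ be a closed complex hyperbolic surface. The action of $\pi_1(M)$ on $\tM$ shows that Theorem~\ref{B} fails in dimension $4$. For Theorem~\ref{A}, recall that the curvature operator of $M$ is nonpositive. A small conformal change of the metric, with a factor which is strictly convex near one of its critical points, makes this operator negative definite on an open set and keeps the sectional curvature negative. A smooth pluriharmonic map from $M$ to the new metric satisfies $R(df\xi_a,df\xi_b)df\bar\xi_c=0$, so it has real rank at most $2$ over that open set. It cannot have degree one. Hence the harmonic map homotopic to the identity is not pluriharmonic.

Discreteness of the orbits is needed in the second case of Theorem~\ref{B}. This is shown by a torsion-free irreducible cocompact lattice in ${\rm PSL}_2(\R)\times{\rm PSL}_2(\R)$, acting on one of the two hyperbolic planes.

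Proposition~\ref{siu} holds for every equivariant harmonic map, with no hypothesis on the action. So does the equation $B_{a\bar b}=0$ in the polyhedral case, which says that $f$ is pluriharmonic in the classical sense on any open set that it maps into an open cell. The hypothesis on $\partial_\infty X$ serves only to ensure that harmonic maps exist for all K\"ahler metrics. We have not treated the factorization of actions which fix a point at infinity.

Finally, the proof of Theorem~\ref{B} produces a fibration for $\kappa=0$ as well, provided that $\Omega\wedge\Omega=0$. We do not know whether this condition is automatic for a properly discontinuous cocompact action on a $\cat(0)$ space of dimension at most $3$. It would follow if $[\Omega]$ were known to vanish on $\pi_2(M)$.

\end{document}
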